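\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
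\DeclareMathOperator{\Proj}{Proj}

\title{Ancient K\"ahler-Ricci flows and repelling degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the noncollapsed ancient solutions of the K\"ahler-Ricci flow in the anticanonical class of a Fano manifold, in every dimension. They correspond bijectively to degenerations of the manifold to a possibly singular K\"ahler-Ricci soliton, in the direction opposite to that of an optimal degeneration, together with a choice of soliton metric on the central fibre.

We give two applications. Firstly, we determine algebro-geometrically which pairs of solitons are joined by a flow line. Secondly, we show that each K\"ahler-Einstein Fano hypersurface of degree at least two gives rise to an ancient solution on projective space. Already on $\pr^3$ these have moduli and generically no holomorphic symmetries.
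\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow is ancient if it exists for all negative times. Such solutions model singularities, and one would like to list them. The compact noncollapsed ones are classified in dimension three \cite{BDS}, but in higher dimensions little is known without assumptions on curvature or symmetry. For the normalised K\"ahler-Ricci flow
\begin{equation}\label{eq:KRF}
\partial_t\omega=\omega-\Ric\omega,\qquad \omega\in 2\pi c_1(X),
\end{equation}
on a Fano manifold $X$, the other end of time is governed completely by algebraic geometry.

\begin{theorem}\cite{CW,Bam,CSW,DS,HL}\label{thm:forward}
As $t\to+\infty$ the flow converges to a K\"ahler-Ricci soliton on a $\Q$-Fano variety which depends only on $X$. This variety is obtained from $X$ by two degenerations, the first being the $\R$-degeneration with maximal H-invariant.
\end{theorem}

The H-functional decreases along the flow and its critical points are the solitons \cite{He,DS}. So Theorem \ref{thm:forward} describes the stable sets of a Morse theory, just as the Harder-Narasimhan stratification does for the Yang-Mills flow. Our subject is the other half of this picture, namely the unstable sets. These consist of ancient solutions.

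An $\R$-degeneration $\F$ of $X$ induces a vector field $\xi_\F$ on its central fibre $Z$. For the optimal degeneration, the soliton vector field is $\xi_\F$ itself. We call $\F$ \emph{repelling} if instead $Z$ is a $\Q$-Fano variety admitting a soliton with vector field $-\xi_\F$. An ancient solution is \emph{noncollapsed} if its Perelman entropy is bounded below.

\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold. The noncollapsed ancient solutions of \eqref{eq:KRF} are in natural bijection with the pairs $(\F,\omega_Z)$, where $\F$ is a repelling degeneration of $X$ and $\omega_Z$ is a K\"ahler-Ricci soliton on its central fibre with vector field $-\xi_\F$. The solution attached to $(\F,\omega_Z)$ converges to $\omega_Z$ as $t\to-\infty$, exponentially fast at the level of potentials.
\end{theorem}

Nothing is assumed about curvature or symmetry, and the singularities of $Z$ need not be isolated or of quotient type. The precise form of the correspondence is Theorem \ref{thm:precise}. Both ingredients of the data can be described algebraically. The existence of a soliton on $Z$ is equivalent to a weighted K-polystability condition \cite{HL2,BLXZ}, and the possible metrics $\omega_Z$ then form the symmetric space of the reductive group $\Aut(Z,\xi_\F)$. The trivial degeneration accounts for the K\"ahler-Einstein metrics on $X$, and product degenerations account for the other solitons on $X$.

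One consequence is that the two ends of time behave differently. Going forwards two degenerations may be needed, while going backwards one always suffices.

\begin{corollary}\label{cor:limit}
A noncollapsed ancient solution has a unique Gromov-Hausdorff limit as $t\to-\infty$. It is a soliton on the central fibre of a special test-configuration for $X$.
\end{corollary}

Combining the two theorems identifies the flow lines between critical points.

\begin{corollary}\label{cor:lines}
Let $Z$ and $Y$ be $\Q$-Fano varieties with K\"ahler-Ricci solitons. There is a smooth noncollapsed flow running from $Z$ at $t=-\infty$ to $Y$ at $t=+\infty$ if and only if some Fano manifold has a repelling degeneration to $Z$ and has $Y$ as the result of its two-step optimal degeneration.
\end{corollary}

Repelling degenerations are easy to find, so we also obtain many examples.

\begin{corollary}\label{cor:examples}
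Let $D\subset\pr^n$ be a smooth hypersurface of degree $2\leq d\leq n$ admitting a K\"ahler-Einstein metric. Then $\pr^n$ carries a noncollapsed ancient solution which runs from a soliton on the projective cone over $(D,\mathcal O(d))$ to the Fubini-Study metric. The solution determines $D$. In particular the smooth cubic surfaces give a four-dimensional complex family of inequivalent ancient solutions on $\pr^3$, whose general member is preserved by no nontrivial automorphism.
\end{corollary}

Near a smooth soliton, ancient Ricci flows can be produced from unstable directions \cite{Kr}, and the K\"ahler-Ricci flow on small deformations of a smooth soliton is studied in \cite{TZZ}. Deruelle-Ozuch \cite{DO} construct ancient flows out of four-dimensional orbifold solitons by gluing. The results closest in spirit to Theorem \ref{thm:main} concern other equations. Wilkin \cite{Wil} describes the unstable sets of the Yang-Mills-Higgs flow. Conlon-Hein \cite{CH} classify asymptotically conical Calabi-Yau manifolds by deformations of negative weight, and Corollary \ref{cor:limit} is a parabolic counterpart of the theorem of Sun-Zhang \cite{SZ} that there is no semistability at infinity. Recent work on the K\"ahler-Ricci flow, such as \cite{HZ,JS,Asy}, concerns finite-time singularities or the limit $t\to+\infty$. As far as we know, both the existence and the uniqueness in Theorem \ref{thm:main} are new.

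Our proof relies on the compactness theory of Chen-Wang \cite{CW} and Bamler \cite{Bam}, and on the theory of singular solitons of Berman-Witt Nystr\"om \cite{BWN}. The main difficulty is to compare metrics on $X$ and on $Z$ with errors that are a \emph{power} of the distance between the two varieties, while knowing nothing about the geometry near the singular set. We do this using Skoda's division theorem. We then adapt the inequality $H(\omega)\geq H(\X)$ of \cite{He,DS} to show that the H-functional converges exponentially as $t\to-\infty$, which produces the repelling degeneration. Existence and uniqueness come from a decay estimate modelled on the elliptic arguments of Chiu-Sz\'ekelyhidi \cite{CS}.

\

\noindent{\bf Notation and conventions:} We assume $n=\dim X\geq2$ and write $R_k=H^0(X,-kK_X)$. Metrics $\varphi$ on $-K_X$ are written additively, so $e^{-\varphi}$ is a volume form and $\omega=\ddb\varphi$ is the curvature. We set $dV=\omega^n/((2\pi)^nn!)$ and $\Delta=\tr_\omega\ddb$, and $S$ is the scalar curvature. For a holomorphic vector field $\eta$ we write $\exp(s\eta)$ for the flow of $\mathrm{Re}\,\eta$. A section $\sigma$ of $-kK$ has \emph{weight} $\lambda$ if $\exp(s\eta)^*\sigma=e^{s\lambda/2}\sigma$, and the Hamiltonian of $\eta$ is $\theta_\eta=\frac{d}{ds}\exp(s\eta)^*\varphi|_{s=0}$. The letters $a,c$ denote small positive constants and $C$ a large one, and they may change from line to line.

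\section{Repelling degenerations}

\subsection{Algebraic aspects}\label{sec:alg}

Following \cite{DS}, an \emph{$\R$-degeneration} of $X$ is a decreasing multiplicative $\R$-filtration $\F$ of $\bigoplus_{m|k}R_k$, for some $m$, with finitely generated associated graded ring. We identify filtrations that agree for sufficiently divisible $k$, so we may always replace $m$ by a multiple. We call $\F$ \emph{special} if $Z=\Proj\gr\F$ is $\Q$-Fano. We can then assume that $\gr\F=\bigoplus_{m|k}H^0(Z,-kK_Z)$ and that this ring is generated in degree $m$. We always shift $\F$, by a constant multiple of $k$, so that the filtration index is the weight of a holomorphic vector field $\xi_\F$ on $Z$.

\begin{definition}
A special $\R$-degeneration is \emph{repelling} if its central fibre admits a K\"ahler-Ricci soliton with vector field $-\xi_\F$.
\end{definition}

Fix any special $\R$-degeneration and put $\xi=-\xi_\F$. Choose a basis $y_i$ of $R_m$ adapted to $\F$, where $y_i$ has index $-\lambda_i$, and let $\Lambda=\mathrm{diag}(\lambda_i)$. The basis $y(t)=e^{t\Lambda/2}y$ embeds $X$ as a subvariety $X_t$ of a projective space $\pr$. Then $X_t\to Z$ in the Hilbert scheme as $t\to-\infty$, and $\Lambda$ is the action of $\xi$.

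Let $T$ be the compact torus generated by $\sqrt{-1}\Lambda$, of dimension $r$. Every direction in $T$ close to $\Lambda$ also degenerates $X$ to $Z$ (see \cite{CSW,DS}). Choose independent integral elements $\eta_1,\dots,\eta_r$ in such directions with $\Lambda/2=\sum c_i\eta_i$ and $c_i>0$. Applying $\prod z_i^{\eta_i}$ to a Gr\"obner basis of the ideal of $X$ gives a flat family $\X\subset\pr\times\C^r$ with
\[ \X_0=Z,\qquad X_t=\X_{z(t)},\qquad z(t)=(e^{c_1t},\dots,e^{c_rt}). \]
All fibres over the coordinate hyperplanes equal $Z$. So $\X$ is normal and its vertical boundary divisors are principal, and hence $\mathcal O(1)\cong-mK_{\X/\C^r}$. The Fubini-Study metric therefore defines a $T$-invariant metric $\varphi_\FS$ on $-K_{\X/\C^r}$, with curvature $\omega_\FS$. By our choice of shift, it equals $\frac1m\log\sum|y_i(t)|^2$ on $X_t$. Let $\mu_z$ be the measure $e^{-\varphi_\FS}$ on $\X_z$.

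Choose a vector $\sigma$ of homogeneous polynomials of a common degree $d$ whose common zero set in $Z$ is the singular set. Scale it so that $\beta=\log(|\sigma|^2/|y|^{2d})\leq0$. Then $\ddb\beta\geq-C\omega_\FS$. We write $G_\rho=\{\beta\geq2\log\rho\}\subset\pr$, and $|x-x'|$ for the distance in $\pr$.

\begin{lemma}\label{lem:loj}
There is a $p$ such that the following hold for small $\rho$ and $|z|\leq\rho^p$.
\begin{enumerate}[(i)]
\item The Hausdorff distance from $\X_z$ to $Z$ is at most $|z|^{1/p}$, and each point of $\X_z$ is within $\rho^{1/p}$ of $\X_z\cap G_\rho$.
\item Let $x\in\X_z\cap G_\rho$ and $x'\in\X_{z'}$, with $\epsilon=|x-x'|+|z|+|z'|\leq\rho^p$. Then both are smooth points. The tangent planes at the two points differ by at most $\rho^{-p}\epsilon$, and so do the logarithms of the densities $\mu_z/\omega_\FS^n$ and $\mu_{z'}/\omega_\FS^n$.
\item Normal projection embeds $Z\cap G_\rho$ in $\X_z$, and is within $\rho^{-p}|z|$ of the inclusion in $C^1$.
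\end{enumerate}
\end{lemma}

\begin{proof}
The fibres vary continuously, $Z_\reg$ is dense in $Z$, and $\X\to\C^r$ is smooth along the compact set $Z\cap G_\rho$. So the statements hold with some constants and moduli in place of the powers of $\rho$ and $|z|$. These can be chosen to be semialgebraic functions of $\rho$ and $|z|$, and such functions are bounded by powers.
\end{proof}

\begin{lemma}\label{lem:measure}
For small $z$ there are a set $Z'\subset Z$ and a map $f:Z'\to\X_z$, moving points by at most $|z|^a$, such that
\[ \mu_0(Z\setminus Z')+\|\mu_z-f_*(\mu_0|_{Z'})\|\leq C|z|^a \]
in the total variation norm.
\end{lemma}

\begin{proof}
Take $Z'=Z\cap G_\rho$, with $\rho$ a small power of $|z|$, and let $f$ be normal projection. Since $Z$ is log terminal, $\mu_0(Z\setminus Z')\leq C\rho^a$. By Lemma \ref{lem:loj} the two measures agree on $f(Z')$ up to a factor $1+O(|z|^a)$. It is therefore enough to show that $\mu_z(\X_z)\leq\mu_0(Z)$.

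We may assume that no coordinate of $z$ vanishes. The fibres over the line $\C z$ then form a special test-configuration. The function $s\mapsto-\log\mu_{e^sz}(\X_{e^sz})$ is convex by Berndtsson's theorem \cite{Bern}. It tends to $-\log\mu_0(Z)$ as $s\to-\infty$, because the total mass is continuous at a log terminal central fibre \cite{Li,DGG}. Hence it is nondecreasing, which gives the claim.
\end{proof}

\subsection{Analytic aspects}

Given a solution of \eqref{eq:KRF}, we normalise its potentials $\varphi_t$ so that $\mu=e^{-\varphi_t}$ is a probability measure. Then
\[ \theta:=\dot\varphi=\log\frac{dV}{\mu}-h,\qquad h(t):=\int_X\log\frac{dV}{\mu}\,d\mu. \]
Up to a constant, $h$ is a negative multiple of the H-functional of \cite{DS}. Differentiating gives
\[ \dot\theta=\Delta\theta+\theta-Q,\qquad Q:=h'=\int_X(|\db\theta|^2-\theta^2)\,d\mu. \]
Let $L=\db^*\db$ act on $L^2(\mu)$. The Bochner formula
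\begin{equation}\label{eq:bochner}
\|Lu\|^2=\|\db u\|^2+\|\bar\nabla\bar\nabla u\|^2
\end{equation}
shows that $L\geq1$ on functions of mean zero. In particular $Q\geq0$.

A \emph{soliton} on a $\Q$-Fano variety $Z$ is a continuous positively curved metric $\chi$ on $-K_Z$, smooth on $Z_\reg$, such that $\exp(t\xi)^*\chi$ solves the flow for a holomorphic vector field $\xi$. Thus $\theta=\theta_\xi$. We use the following facts from \cite{BWN}.
\begin{itemize}
\item Solitons with vector field $\xi$ are unique modulo $\Aut(Z,\xi)$, and this group is reductive. The pair $(Z,\xi)$ is K-polystable, and the modified Ding functional is bounded below.
\item Let $\lambda_i(\eta)$ be the weights of $\eta$ on $H^0(Z,-kK_Z)$, where $\mathrm{Im}\,\eta$ lies in the torus generated by $\mathrm{Im}\,\xi$. The function $\lim_k k^{-n}\sum_i e^{-\lambda_i(\eta)/k}$ has its unique minimum at $\eta=\xi$, and the minimum is $e^h$.
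\end{itemize}

We say that a flow has \emph{class $\K(A)$} on $[t_0,\infty)$ if it exists on $[t_0-3,\infty)$ and Perelman's $\mu$-functional is at least $-A$ there, at all scales up to the scale of the extinction time. By Perelman's monotonicity \cite{Per} it is enough to check this at the initial time. An ancient solution is \emph{noncollapsed} if it has class $\K(A)$ on $\R$ for some $A$. Since ancient solutions have $S\geq0$, this is equivalent to a lower bound for the $\nu$-functional.

Write $\rho_k=\sum|s_i|^2e^{-k\varphi}$, where $s_i$ is an orthonormal basis of $R_k$ for the measure $dV$. The next result collects the estimates of Perelman \cite{ST,Jiang}, the resulting Sobolev and heat kernel bounds \cite{Zha}, and the compactness theory of \cite{CW,Bam}.

\begin{theorem}\label{thm:compact}
There are $C$ and $m$, depending only on $n$ and $A$, such that the following hold for flows of class $\K(A)$. Here $m$ may be replaced by any multiple.
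\begin{enumerate}[(i)]
\item The quantities $|\theta|$, $|\partial\theta|$, $|S|$, the diameter, the Sobolev constant and the heat kernel across one unit of time are at most $C$. The set where the curvature radius is less than $r$ has volume at most $Cr$.
\item For $k$ divisible by $m$ we have $C^{-1}k^n\leq\rho_k\leq Ck^n$. An orthonormal basis of $R_m$ embeds $X$, with $\omega_\FS\leq C\omega$. The map $\mathrm{Sym}^{k/m}R_m\to R_k$ has a right inverse of norm at most $C_k$.
\item Take any sequence of such flows, embedded as in (ii) at one time. Along a subsequence, the images converge to a projectively normal $\Q$-Fano variety $Z$ embedded by $|-mK_Z|$, and the flows converge to a flow on $Z$. The convergence holds in the Gromov-Hausdorff sense and smoothly over $Z_\reg$, and the spaces $R_k$ converge with their norms. If $h$ is constant along the limit, then the limit is a soliton.
\end{enumerate}
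\end{theorem}

The lower bound for $\rho_k$ is the partial $C^0$ estimate of \cite{CW} for polarised flows, applied to the rescalings $(X,l\omega,-lK_X)$, which satisfy its hypotheses uniformly in $l$ (compare \cite{KZ}). By (i) the measures $\mu$ and $dV$ are uniformly equivalent, so either may be used to define norms. We will also need the estimate
\begin{equation}\label{eq:L1}
\int_X|1-k^{-n}\rho_k|\,dV\leq Ck^{-a}.
\end{equation}
To see this, consider a point with curvature radius at least $k^{-1/4}$. The mean value inequality on the ball of radius $k^{-1/2}\log k$ around it gives $k^{-n}\rho_k\leq1+Ck^{-a}$. The remaining points fill a volume of at most $Ck^{-1/4}$, and there $k^{-n}\rho_k\leq C$. Finally $\int(1-k^{-n}\rho_k)\,dV=O(1/k)$ by Riemann-Roch.

The next result extends the metrics off $X$ with polynomial bounds. The use of Skoda's theorem follows Li \cite{LiThesis}, and Bergman kernels are used to prove H\"older estimates in \cite{GKSS}.

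\begin{proposition}\label{prop:skoda}
There is a $p=p(n,A,m)$ with the following property. Embed a time slice of a flow of class $\K(A)$ by an orthonormal basis of $R_m$. For $m|k$, an orthonormal basis of $R_k$ extends to a vector $P$ of homogeneous polynomials of degree $k/m$ such that
\[ |P(x')-P(x)|\leq k^p\epsilon\,|P(x)| \]
whenever $x$ lies in the affine cone over $X$, $|x'-x|\leq\epsilon|x|$ and $\epsilon\leq k^{-p}$. Moreover $\varphi-\varphi_\FS$ is uniformly H\"older continuous for the distance in $\pr$.
\end{proposition}

\begin{proof}
Let $s^{(k)}$ be $k^{-n/2}$ times an orthonormal basis of $R_k$, so that $|s^{(k)}|^2$ is uniformly equivalent to $e^{k\varphi}$. For $k\geq(n+2)m$, write $k=k'+k''$ as a sum of multiples of $m$ with $k'\geq(n+1)k''$ and $k''\geq k/(2n+4)$.

We apply Skoda's theorem in the global form of \cite{Siu}, whose constant does not depend on the number of generators. It shows that any $s\in R_k$ can be written as $\sum_i s_i^{(k'')}t_i$ with $t_i\in R_{k'}$ and $\sum\|t_i\|^2\leq C\|s\|^2$. The solution of least norm depends linearly on $s$. Taking the transpose,
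\[ s^{(k)}=M\big(s^{(k')}\otimes s^{(k'')}\big) \]
for a linear map $M$ whose operator norm is bounded independently of $k$.

Use this formula to define the polynomial extensions recursively, starting from Theorem \ref{thm:compact}(ii) for $k<(n+2)m$. Let $\epsilon_k$ be the relative change of the extension of $s^{(k)}$ from $x$ to $x'$. On the cone over $X$ the norm $|s^{(k)}|$ is uniformly equivalent to $|s^{(k')}||s^{(k'')}|$, so
\[ \epsilon_k\leq C(\epsilon_{k'}+\epsilon_{k''}+\epsilon_{k'}\epsilon_{k''}). \]
The bound $\epsilon_k\leq k^p\epsilon$ follows by induction once $3C(1-\frac1{2n+4})^p\leq1$ and $p$ is large enough for the initial cases.

Finally, $\frac1k\log|s^{(k)}|^2$ is within $C/k$ of $\varphi$. So $\varphi-\varphi_\FS$ changes by at most $C/k$ over distances $ck^{-p}$, which is the H\"older estimate.
\end{proof}

In particular the potentials converge uniformly in Theorem \ref{thm:compact}(iii). All of these estimates persist, with other constants, for bases within a bounded distance of an orthonormal one.

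\begin{definition}
Let $\F$ be repelling and let $\chi$ be a soliton on $Z$ with vector field $\xi=-\xi_\F$. Extend $\chi-\varphi_\FS$ from $Z$ to a continuous function $v_\chi$ on $\pr$. For a flow $\varphi_t$ on $X$ put
\[ D(t,\chi)=\osc_{X_t}(\varphi_t-\varphi_\FS-v_\chi). \]
An ancient solution \emph{emerges from} $(\F,\chi)$ if $D(t,\chi)\to0$ as $t\to-\infty$.
\end{definition}

This notion does not depend on the extension or on $m$. Nor does it depend on the adapted basis, because a change of basis $u$ acting trivially on $\gr\F$ satisfies $e^{t\Lambda/2}ue^{-t\Lambda/2}\to1$. We will see that $v_\chi$ can be taken H\"older continuous, and we always make such a choice. We can now state Theorem \ref{thm:main} precisely.

\begin{theorem}\label{thm:precise}
Each noncollapsed ancient solution emerges from exactly one pair $(\F,\chi)$. Exactly one noncollapsed ancient solution emerges from each pair, and it satisfies $D(t,\chi)\leq Ce^{ct}$ for $t\leq0$.
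\end{theorem}

\section{The H-functional along ancient solutions}

Throughout this section $\varphi_t$ is a noncollapsed ancient solution. The function $h$ is bounded and nondecreasing, so it has a limit $h_-$ as $t\to-\infty$. Hence every limit in Theorem \ref{thm:compact}(iii) along times $t_j\to-\infty$ is a soliton. We call these the \emph{backward limits}. Our goal is the following.

\begin{theorem}\label{thm:backward}
There are a repelling degeneration $\F$ of $X$, a soliton $\chi$ with vector field $-\xi_\F$ on its central fibre, and times $t_j\to-\infty$, such that $D(t_j,\chi)\to0$.
\end{theorem}

Give $R_k$ the norm $\|s\|_t^2=\int|s|^2e^{-k\varphi_t}d\mu$. Let $\Pi$ be the orthogonal projection onto holomorphic sections, and define a self-adjoint operator on $R_k$ by $\Theta s=(k+1)\Pi(\theta s)$. Then $\frac{d}{dt}\|s\|_t^2=-\langle\Theta s,s\rangle$. On a soliton the eigenvalues of $\Theta$ are the weights of $\xi$.

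\begin{lemma}\label{lem:curv}
We have $\int_t^{t+1}\|\dot\Theta\|\leq C_k\,(h(t+1)-h(t))^{1/4}$.
\end{lemma}

\begin{proof}
Put $q=k+1$ and $E=(L-1)\theta=|\partial\theta|^2-\Delta\theta-\theta$, so that $\dot\theta=|\partial\theta|^2-E-Q$. Differentiating $\|s\|^2_t$ twice gives
\[ \langle\dot\Theta s,s\rangle=q\langle\dot\theta s,s\rangle-q^2\|u\|^2,\qquad u=(1-\Pi)(\theta s). \]
Let $\alpha=\db u=s\,\db\theta$. H\"ormander's estimate gives $q\|u\|^2\leq\|\alpha\|^2$. In the other direction, the Bochner-Kodaira formula gives
\[ \|\alpha\|^4\leq\|u\|^2\|\db^*\alpha\|^2=\|u\|^2\big(q\|\alpha\|^2+\|\bar\nabla\alpha\|^2\big), \]
and so $q\|u\|^2\geq\|\alpha\|^2-q^{-1}\|\bar\nabla\alpha\|^2$. Now $|s|^2e^{-k\varphi}\leq C_k\|s\|^2$, and \eqref{eq:bochner} shows that $\|\bar\nabla\bar\nabla\theta\|^2=\|E\|^2+Q$. As $E$ is bounded, we obtain
\[ \|\dot\Theta\|\leq C_k(Q+\|E\|). \]
The form $\langle(L-1)\cdot,\cdot\rangle$ is nonnegative on functions of mean zero. The Cauchy-Schwarz inequality for it gives $\|E\|^2\leq Q^{1/2}\|\db E\|$. Finally, the standard evolution equations \cite{ST} give
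\[ (\partial_t-\Delta)E=E+Q-|\nabla\nabla\theta|^2. \]
So $(\partial_t-\Delta)(E+C)^2\leq C'-2|\partial E|^2$, and integrating gives $\int_t^{t+1}\|\db E\|^2\leq C$. The result follows from H\"older's inequality.
\end{proof}

We first find a degeneration that tracks the flow up to subexponential errors. This is the argument of Chen-Sun-Wang \cite{CSW} with time reversed.

\begin{proposition}\label{prop:filtration}
There is a special $\R$-degeneration of $X$, with central fibre $W$ and with $y(t)$, $\Lambda$, $\xi$ as in Section \ref{sec:alg}, such that the following hold.
\begin{enumerate}[(i)]
\item The Gram matrix of $y(t)$ for $\|\cdot\|_t$ and its inverse are $e^{o(t)}$ as $t\to-\infty$.
\item The weights $\lambda_i$ of $\xi$ on $H^0(W,-kK_W)$ satisfy $k^{-n}\sum_i e^{-\lambda_i/k}=e^{h_-}+O(1/k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $k$. The weights of the vector field of a soliton are determined by the multigraded Hilbert function of its anticanonical ring, through the minimisation property. There are only countably many such functions. So the limit set of the spectrum of $\Theta$, as $t\to-\infty$, is countable. It is also connected. Hence the spectrum converges, and its limit consists of the weights on any backward limit.

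For $0\neq s\in R_k$ put $\ell(t)=-\frac{d}{dt}\log\|s\|^2_t$. Then
\[ \dot\ell=\frac{\langle\dot\Theta s,s\rangle-\|(\Theta-\ell)s\|^2}{\|s\|^2}. \]
Let $[\lambda,\lambda']$ be an interval that avoids the limiting spectrum. By Lemma \ref{lem:curv} there is a time, independent of $s$, before which $\ell$ can neither cross this interval upwards nor stay in it for long. It follows that $\ell(t)$ converges to a limiting eigenvalue $\lambda(s)$ as $t\to-\infty$, and that $\|s\|_t^2=e^{-t\lambda(s)+o(t)}$.

Suppose that $j$ of the limiting eigenvalues lie below such an interval. Take the corresponding spectral subspaces of $\Theta$ at a sequence of times tending to $-\infty$. A limit of them is a subspace of dimension $j$ on which $\lambda(s)\leq\lambda'$. So there is a basis $s_i$ with $\lambda(s_i)$ at most the $i$-th limiting eigenvalue $\lambda_i$. The determinant of its Gram matrix is $e^{-t\sum\lambda_i+o(t)}$. By Hadamard's inequality $\lambda(s_i)=\lambda_i$, and the basis $e^{t\lambda_i/2}s_i$ satisfies (i).

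Let $y$ be this basis for $k=m$, and let $W=\lim_{t\to-\infty}X_t$. The convergence $X_t\to W$ is exponential, and $y(t)$ is within $e^{o(t)}$ of an orthonormal basis. So every backward limit lies in the closure of the projective orbit of $W$. By openness, as in \cite{CSW}, $W$ is a projectively normal $\Q$-Fano variety. Thus $y$ and $\Lambda$ define a special $\R$-degeneration.

Its shift is the correct one. Indeed, (i) and Theorem \ref{thm:compact}(ii) give $\int_X(\sum|y_i(t)|^2)^{-1/m}=e^{o(t)}$, and by Lemma \ref{lem:measure} any other shift would make this integral grow or decay exponentially.

Choose monomials of degree $k/m$ forming a basis of $H^0(W,-kK_W)$. Evaluated on $y(t)$, they form a basis of $R_k$ within $e^{o(t)}$ of an orthonormal one, by (i) and Theorem \ref{thm:compact}(ii). Comparing growth rates, the weights of $\xi$ on $H^0(W,-kK_W)$ are the limiting eigenvalues of $\Theta$ on $R_k$. They are therefore the weights on any backward limit, so the sum in (ii) tends to $e^{h_-}$. Passing to a monomial initial ideal writes it as a finite sum of Riemann sums over simplices, which gives the error $O(1/k)$.
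\end{proof}

At this point we do not know that $W$ admits a soliton. The key step is the next estimate. On $W$ itself, the argument of \cite{He,DS} applied to the product degeneration along $\xi$ would bound $h$ above by $h_-$. We show that this bound transfers to $X$ with an exponentially small error.

\begin{proposition}\label{prop:gap}
We have $h(t)-h_-\leq Ce^{ct}$ as $t\to-\infty$.
\end{proposition}

\begin{proof}
Fix $t\ll0$, and let $k$ be a multiple of $m$ comparable to $e^{-\gamma t}$, where $\gamma>0$ is small. Let $P$ be the vector of polynomials given by Proposition \ref{prop:skoda}, written in the coordinates $y(t)$, and extending a basis that is orthonormal for $dV$. Put $\Psi=\frac1k\log|P|^2$. On $X=X_t$ we have
\begin{equation}\label{eq:Psi}
e^{-\Psi}=\rho_k^{-1/k}\mu=(1+O(k^{-1}\log k))\mu.
\end{equation}
By Proposition \ref{prop:filtration}(i), changing to the coordinates $y(t)$ costs only a factor $e^{o(t)}$ in Proposition \ref{prop:skoda}. So for small $\gamma$ the metric $\Psi$ is also smooth on $W$. Moreover Lemma \ref{lem:measure} shows that, for any Hermitian matrix $B$,
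\begin{equation}\label{eq:transfer}
\left|\int_X\frac{\langle BP,P\rangle}{|P|^2}e^{-\Psi}-\int_W\frac{\langle BP,P\rangle}{|P|^2}e^{-\Psi}\right|\leq\|B\|\,k^pe^{ct},
\end{equation}
where $c$ does not depend on $\gamma$.

If $B$ is a projection of rank one, the first integral is at least $C^{-1}k^{-n}$. So for small $\gamma$ the components of $P|_W$ are linearly independent, and they form a basis of $H^0(W,-kK_W)$. After a unitary change of basis, we may assume that $P_i|_W$ is a sum of sections of weights at least $\lambda_i$, where $\lambda_i$ runs through the weights of $\xi$. Define
\[ \Psi_s=\frac1k\log\sum_ie^{s\lambda_i}|P_i|^2,\qquad U=\frac{d}{ds}\Psi_s\Big|_{s=0}=\frac{\sum_i\lambda_i|P_i|^2}{k|P|^2}. \]
Note that $|U|\leq C$.

For $s\geq0$ we have $\Psi_s\leq\exp(s\xi)^*\varphi_\FS+C_k$ on $W$. So $-\log\int_We^{-\Psi_s}$ is bounded above. It is also convex in $s$, by Berndtsson's theorem for $\Q$-Fano varieties \cite{BBEGZ}. Its derivative at $s=0$ is therefore nonpositive, which says that $\int_WUe^{-\Psi}\leq0$. By \eqref{eq:Psi} and \eqref{eq:transfer},
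\[ \int_XU\,d\mu\leq Ck^pe^{ct}+Ck^{-1}\log k. \]
Jensen's inequality, followed by \eqref{eq:L1} and Proposition \ref{prop:filtration}(ii), gives
\[ \int_Xe^{-U}dV\leq\sum_ie^{-\lambda_i/k}\int_X\frac{|P_i|^2e^{-k\varphi}}{\rho_k}\,dV\leq e^{h_-}+Ck^{-a}. \]
A second application of Jensen's inequality gives
\[ h(t)\leq\int_XU\,d\mu+\log\int_Xe^{-U}dV\leq h_-+Ck^pe^{ct}+Ck^{-a}. \]
For small $\gamma$ both error terms decay exponentially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:backward}]
Evolve an orthonormal basis $e(t)$ of $R_m$ by $\dot e=\frac12\Theta e$. It stays orthonormal, and the matrix $b(t)$ of $\Theta$ in this basis has derivative equal to the matrix of $\dot\Theta$. By Lemma \ref{lem:curv} and Proposition \ref{prop:gap}, $b(t)$ converges exponentially as $t\to-\infty$. After a constant unitary change of basis, the limit is a diagonal matrix $\Lambda$.

Since $b-\Lambda$ is integrable, Levinson's theorem \cite[Chapter 3]{CL} applies to the system $\dot e=\frac12be$. It gives a basis $y$ of $R_m$ with
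\[ e(t)=(1+o(1))\,e^{t\Lambda/2}y. \]
Thus $y(t)=e^{t\Lambda/2}y$ is asymptotically orthonormal. Apply Theorem \ref{thm:compact}(iii) with these bases. The variety $Z=\lim X_t$ is $\Q$-Fano, and along some sequence $t_j\to-\infty$ the potentials converge uniformly to a soliton $\chi$ on $Z$. Its vector field acts on $H^0(Z,-mK_Z)$ by $\lim b(t)=\Lambda$. So the $\R$-degeneration defined by $y$ and $\Lambda$ is repelling, and $D(t_j,\chi)\to0$.
\end{proof}

\section{Existence and uniqueness}

We now fix a repelling degeneration $\F$, with central fibre $Z$ and $\xi=-\xi_\F$. All solitons on $Z$ will have vector field $\xi$. The proof of Theorem \ref{thm:precise} rests on the following stability result.

\begin{theorem}\label{thm:stability}
Given a soliton $\chi$ and a constant $A$, there are $t_0$, $\epsilon_0$, $c$ and $C$ with the following property. If a flow on $X$ has class $\K(A)$ on $[s,\infty)$, with $s\leq t_0$ and $D(s,\chi)\leq\epsilon_0$, then
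\[ D(t,\chi)\leq C\big(D(s,\chi)+e^{ct}\big)\qquad\text{for } s\leq t\leq t_0. \]
\end{theorem}

On a fixed fibre $\X_z$ it is convenient to add a function of time to the potentials, so that $v=\varphi-\varphi_\FS$ solves
\begin{equation}\label{eq:v}
\dot v=\log\frac{dV}{\mu_z}+v.
\end{equation}
If $v$ solves this equation, so does $v+be^t$ for any $b\in\R$. We begin by showing that there are flows to which Theorem \ref{thm:stability} applies.

\begin{proposition}\label{prop:approx}
There is an $A_0$ with the following property. For every soliton $\chi$ on $Z$ and all $s\ll0$, there is a flow on $X$ of class $\K(A_0)$ on $[s,\infty)$, such that these flows satisfy $D(s,\chi)\to0$ as $s\to-\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: initial metrics.} On a smooth fibre $\X_z$, solve
\[ \omega^n=(\omega_\FS+\ddb v)^n=c_z\mu_z,\qquad\sup v=0, \]
by Yau's theorem. Then $\Ric\omega=\omega_\FS>0$, and $c_z$ has a positive limit as $z\to0$ by Lemma \ref{lem:measure}. We claim that these metrics have uniform bounds for small $z$.

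Fix a coordinate ball in $Z_\reg$, and let $U$ be a nearby ball in $\X_z$. The integral of $\tr_{\omega_\FS}\omega$ over $U$ is bounded cohomologically. So the $\omega$-length of the straight segment between two points of $U$ is bounded on average. Some ball of bounded radius thus has volume bounded below, and since $\Ric\omega>0$ the diameter is bounded (this argument is from \cite{Tos}). The Sobolev constant and the Green's function are then controlled.

From $\Delta v\leq n$ we see that the mean of $v$ over $U$ is at most $\inf v+C$. On the other hand, $\sup v$ exceeds this mean by at most $C$. Over compact subsets of $Z_\reg$ this follows from the mean value inequality along a chain of balls. Near a singular point it follows from the maximum principle on small linear curve sections, whose boundaries can be kept close to a compact subset of $Z_\reg$. So $v$ is bounded. The Chern-Lu inequality then gives $\omega_\FS\leq C\omega$, and $\theta$ is bounded because it equals $v$ up to a constant.

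By the Sobolev bound, the flows starting from these metrics have class $\K(A_0)$ on $[3,\infty)$, where $A_0$ depends only on $Z\subset\pr$. From now on we replace $m$ by a multiple for which Theorem \ref{thm:compact} applies.

\emph{Step 2: the limit $z\to0$.} On bounded time intervals, the maximum principle bounds $v$ and $\dot v$, and the parabolic Schwarz lemma gives $\omega_\FS\leq C\omega$. So the flows subconverge, smoothly over $Z_\reg$, to a bounded solution of \eqref{eq:v} on $Z$. Its initial value is the unique normalised bounded solution of the Monge-Amp\`ere equation on $Z$ \cite{EGZ}, and hence is $T$-invariant.

Such solutions of \eqref{eq:v} are determined by their initial values. To see this, apply the maximum principle to $e^{-t}(v'-v)+\kappa\beta-C\kappa t$ and let $\kappa\to0$. The limit flow is therefore unique and $T$-invariant. For $t\geq3$ the convergence is uniform, by Proposition \ref{prop:skoda}.

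\emph{Step 3: the limit flow approaches a soliton.} Along the flow on $Z$, let $u$ be the Hamiltonian of $\xi$, and let $\mu_u$ be the probability measure proportional to $e^{-u}dV$. We have $\int\theta\,d\mu=\int u\,d\mu=0$. Also $\int u\,d\mu_u=0$, by the minimising property of $\xi$. The derivative of the modified Ding functional along the flow \cite{BWN} is therefore
\[ -\int_Z\theta\,d\mu_u=-\int_Z(\theta-u)\,d(\mu_u-\mu)=-\int_Z\log\frac{\mu_u}{\mu}\,d(\mu_u-\mu)\leq-\|\mu_u-\mu\|^2. \]
The functional is bounded below, so $\|\mu_u-\mu\|\to0$ along a sequence of times $t_j\to\infty$.

Embed $Z$ at time $t_j$ by an orthonormal basis of $T$-eigenvectors. This moves $Z$ by an element $g_j$ of the centraliser $G$ of $T$ in the linear group. By Theorem \ref{thm:compact} and a diagonal argument, $g_jZ$ subconverges to a variety $Z'$, and the potentials converge uniformly. In the limit $\theta=u$, so we obtain a soliton on $Z'$ with vector field $\xi$. Since $\Aut(Z',\xi)$ is reductive, Luna's slice theorem gives a $T$-equivariant test-configuration from $Z$ to $Z'$ \cite{Don}. Its modified Futaki invariant vanishes, so K-polystability of $(Z,\xi)$ implies that $Z'\in G\cdot Z$.

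The orbit map $G\to G\cdot Z$ is open, and solitons on $Z$ are unique modulo automorphisms. So there are $a_j\in G$ preserving $Z$ such that the potentials at time $t_j$, moved by $a_j$, converge uniformly to $\chi$.

Finally, apply Steps 1 and 2 to the family $a_j^{-1}\X$. It is a family of the same kind, with the same central fibre, so we obtain the same $A_0$ and the same limit flow. Run the flow on $a_j^{-1}X_s$ for time $t_j$, move it back by $a_j$, and translate time so that this slice occurs at time $s$. We obtain a flow on $X_s$ for which $\limsup_{s\to-\infty}D(s,\chi)$ tends to zero with $j$. A diagonal argument completes the proof.
\end{proof}

By the uniqueness in Step 2, every soliton flow on $Z$ is, on bounded time intervals, a uniform limit of flows of class $\K(A_0)$ on nearby fibres. In particular $\chi-\varphi_\FS$ is H\"older continuous, and the Sobolev inequality holds on $Z_\reg$. We assume from now on that $A\geq A_0$.

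Next we compare flows on different fibres. Let $v,v'$ solve \eqref{eq:v} for $t\in[0,N]$ on smooth fibres $\X_z,\X_{z'}$, where $|z|,|z'|\leq\delta$. Suppose that both have class $\K(A)$ and are bounded by a given constant. The coordinates on $\pr$ are then within a bounded distance of an orthonormal basis. So $\omega_\FS\leq C\omega$, and $v,v'$ extend to uniformly H\"older functions on $\pr$. Write
\[ \mathsf d_t=\sup_{\X_z\cup\X_{z'}}|v'_t-v_t|,\qquad M=\sup_{t\in[0,N]}\mathsf d_t. \]

\begin{lemma}\label{lem:compare}
Given $N$ and $\epsilon>0$ there are $a,C>0$ such that the following holds for small $\delta$. Let $0\leq s\leq t\leq N$, and let $w$ solve $\dot w=\Delta w+w$ along the first flow, with $w_s=v'_s-v_s$. Then
\[ \sup_{\X_z}(v'_t-v_t)\leq\sup_{\X_z}w_t+\epsilon M+C\delta^a. \]
\end{lemma}

\begin{proof}
We double the variables, as in the theory of viscosity solutions. Choose $\alpha\in(0,1)$ so that $v,v'$ are $\alpha$-H\"older and the Hausdorff distance between the fibres is at most $C\delta^\alpha$. With $p$ as in Lemma \ref{lem:loj}, put
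\[ b=\alpha^2/2,\qquad\rho=\delta^{b/4p},\qquad\kappa=e^NM/|\log\rho|. \]
Let $q(x,x')=|x\wedge x'|^2/(|x|^2|x'|^2)$, which is comparable to the squared distance. On $\X_z\times\X_{z'}\times[s,N]$ consider
\[ \Phi=e^{-t}\big(v'_t(x')-v_t(x)-w_t(x)\big)+\kappa\beta(x)-\delta^{-\alpha}q(x,x')-C_1(\kappa+\delta^{b/2})t. \]
We claim that $\Phi\leq C\delta^b$ if $C_1$ is large.

Let $(x,x',t)$ be a maximum point. Compare $x'$ with the point of $\X_{z'}$ nearest to $x$. Since $v'$ is bounded we first get $|x-x'|\leq C\delta^{\alpha/2}$. The H\"older estimate then improves this to $|x-x'|^2\leq C\delta^{\alpha+b}$. If $t=s$, the claim follows from the H\"older estimate. If $x\notin G_\rho$, it follows because $\kappa\beta(x)\leq-2e^NM$ and $|w|\leq e^NM$.

Suppose then that $t>s$ and $x\in G_\rho$. By Lemma \ref{lem:loj}(ii) there is a local biholomorphism $f:\X_z\to\X_{z'}$ with $f(x)=x'$, whose differential at $x$ differs from the inclusion by at most $C\rho^{-p}(|x-x'|+\delta)$ in an affine chart. The numerator of $q(\cdot,f(\cdot))$ is the squared norm of a holomorphic vector. So at $x$ we have
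\[ \delta^{-\alpha}|\ddb q(\cdot,f(\cdot))|\leq C\delta^{-\alpha}\rho^{-2p}(|x-x'|+\delta)^2\leq C\delta^{b/2}. \]
Similarly $f^*\omega_\FS-\omega_\FS$ and $\log(f^*\mu_{z'}/\mu_z)$ are $O(\delta^{b/2})$ at $x$. Restricting $\Phi$ to the graph of $f$, and using $\omega_\FS\leq C\omega$, we find that
\[ f^*\omega'\leq\omega+\ddb w+C(\kappa+\delta^{b/2})\omega \]
at $x$. By \eqref{eq:v} and the concavity of $\log\det$,
\[ \dot v'(x')-\dot v(x)\leq\Delta w+v'(x')-v(x)+C(\kappa+\delta^{b/2}). \]
For large $C_1$ this gives $\partial_t\Phi<0$, which is impossible at the maximum. The claim is proved.

Now let $\rho'=\rho^{\epsilon'}$ with $\epsilon'>0$ small. For $x\in\X_z\cap G_{\rho'}$, evaluate $\Phi$ at the nearest point $x'$ of $\X_{z'}$. We get
\[ v'_t(x)-v_t(x)\leq w_t(x)+e^{2N}M\Big(2\epsilon'+\frac{C_1N}{|\log\rho|}\Big)+C\delta^{b/2}. \]
The middle term is at most $\epsilon M$ once $\epsilon'$ and $\delta$ are small. Every point of $\X_z$ is within $(\rho')^{1/p}$ of $\X_z\cap G_{\rho'}$, so the H\"older estimate finishes the proof.
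\end{proof}

Apply the lemma to both orderings of the flows. Estimate $w$ by the maximum principle when $s=0$, and by the heat kernel bound when $s=N-1$. This gives
\begin{align}
\mathsf d_t&\leq e^t\mathsf d_0+\epsilon M+C\delta^a,\label{eq:growth}\\
\mathsf d_N&\leq C_0\int_{\X_z\sqcup\X_{z'}}|v'_{N-1}-v_{N-1}|\,dV+\epsilon M+C\delta^a,\label{eq:nonconc}
\end{align}
where $C_0$ \emph{does not depend on $N$}. For $\epsilon\leq\frac12$, the first inequality implies that $M\leq2e^N\mathsf d_0+C\delta^a$. Letting $z'\to0$, both inequalities remain true when $v'$ is a soliton flow on $Z$. If $z=z'$, they hold without the last two terms, directly from the maximum principle.

The last ingredient is the linearised flow. For a soliton $\chi$, let $\mathfrak p$ be the space of holomorphic vector fields $\eta$ that commute with $\xi$ and whose imaginary part is Killing. For $\eta\in\mathfrak p$ the metric $\exp(s\eta)^*\chi$ is a soliton and is convex in $s$. Hence $|\exp(\eta)^*\chi-\chi|\leq C|\eta|$ for $|\eta|\leq1$.

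\begin{lemma}\label{lem:linear}
There are $C,\gamma>0$ with the following property. Let $\psi$ be a bounded solution of $\dot\psi=\Delta\psi+\psi$ on $Z_\reg\times(0,N]$ along the flow $\exp(t\xi)^*\chi$, with $|\psi_1|\leq1$. Then for $t\geq1$,
\[ \psi_t=be^t+\exp(t\xi)^*\theta_\eta+r_t,\qquad\|r_t\|_{L^2}\leq Ce^{-\gamma t}, \]
where $b\in\R$ and $\eta\in\mathfrak p$ satisfy $|b|+|\eta|\leq C$.
\end{lemma}

\begin{proof}
After pulling back by $\exp(-t\xi)$, the equation becomes $\dot\psi=(1-L_\R)\psi$. Here $L_\R$ is the real part of $L$, which is the self-adjoint operator associated with the form $\int|\db\psi|^2d\mu$ on real functions. The singular set has zero capacity, since $\chi$ is bounded. So a bounded solution lies in the form domain and is given by the semigroup. By the Sobolev inequality the spectrum of $L_\R$ is discrete, and its kernel consists of the constants.

Compactly supported functions on $Z_\reg$ can be transplanted to smooth fibres with metrics converging to $\chi$. On these $L\geq1$ on functions of mean zero. So the nonzero eigenvalues of $L_\R$ are at least $1$.

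Suppose that $L_\R u=u$. Approximating and transplanting $u$ gives functions $u_j$ of mean zero on smooth fibres with $\langle(L-1)u_j,u_j\rangle\to0$. Let $u_j'$ be the projection of $u_j$ to the eigenspaces of $L$ with eigenvalue at most $2$. Then $\|u_j-u_j'\|\to0$, and $\|\bar\nabla\bar\nabla u_j'\|\to0$ by \eqref{eq:bochner}. So $\eta=\nabla^{1,0}u$ is holomorphic on $Z_\reg$, and it extends to $Z$ by normality.

It follows that $Lu-u$ is holomorphic, hence constant. Its real part is zero. Its imaginary part is a multiple of the derivative of $u$ along $\mathrm{Im}\,\xi$, which has mean zero. Thus $Lu=u$ and $u$ is $T$-invariant, so $\eta\in\mathfrak p$ and $u=\theta_\eta$. The lemma now follows by expanding in eigenfunctions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Let $\mathcal S$ be the orbit of $\chi$ under a compact neighbourhood of the identity in $\Aut(Z,\xi)$. We claim that there is an $N$ for which the following holds. If $t\ll0$, $\chi'\in\mathcal S$ and $D=D(t,\chi')$ is small, then some $\eta$ in the space $\mathfrak p$ of $\chi'$ satisfies
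\begin{equation}\label{eq:decay}
|\eta|\leq CD,\qquad D\big(t+N,\exp(\eta)^*\chi'\big)\leq\tfrac12D+Ce^{ct}.
\end{equation}

We work on the fixed fibre $X_t$, with $\delta=|z(t)|\leq Ce^{ct}$, and translate the interval $[t,t+N]$ to $[0,N]$. Let $v$ be the given flow and $v'$ the soliton flow starting from $\chi'$. Choose the constants so that $\mathsf d_0\leq D+C\delta^a$. The map $e^{s\Lambda/2}$ preserves $Z$ and changes $\varphi_\FS$ by a smooth function on $\pr$. Hence
\[ D(t+s,\chi')\leq2\mathsf d_s+C\delta^a\qquad\text{for }0\leq s\leq N. \]
Take $\epsilon=e^{-2N}$ in Lemma \ref{lem:compare}. If $D$ is at most a fixed multiple of $\delta^a$, then \eqref{eq:growth} gives \eqref{eq:decay} with $\eta=0$. So if the claim fails, it fails along a sequence with
\[ D_j\to0,\qquad\delta_j^a/D_j\to0,\qquad\chi'_j\to\chi'. \]

By \eqref{eq:growth}, the functions $(v_j-v_j')/D_j$ are bounded by $e^s+1$ at time $s$, for large $j$. Over compact subsets of $Z_\reg$ the two flows have uniform smooth bounds, and they solve the same equation up to errors $O(\delta_j)$. So a subsequence of these functions converges, smoothly on $Z_\reg\times(0,N]$, to a bounded solution $\psi$ of the linearised flow. Let $b$, $\eta$ and $r_s$ be given by Lemma \ref{lem:linear}.

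Choose $\eta_j\to\eta$ in the space $\mathfrak p$ of $\chi_j'$. Replace $v_j'$ by its pullback under $\exp(D_j\eta_j)$, as a metric on $-K_Z$, and add $D_jbe^s$. This is another soliton flow. For the new pair we have $M\leq Ce^ND_j$, with $C$ independent of $N$, and $(v_j-v_j')/D_j\to r_s$ on $Z_\reg$. The volume forms do not concentrate at the singular set. So \eqref{eq:nonconc} gives
\[ \limsup_j\,\mathsf d_N/D_j\leq C(e^{-\gamma N}+e^{-N}), \]
again with $C$ independent of $N$. If $N$ was chosen so that the right hand side is less than $\frac14$, this is a contradiction. The claim follows.

Now iterate \eqref{eq:decay} at the times $t_i=s+iN$, starting from $\chi_0=\chi$. We obtain solitons $\chi_i$ such that $D_i=D(t_i,\chi_i)$ satisfies
\[ D_i\leq2^{-i}D_0+Ce^{ct_i},\qquad\sum_{j\leq i}|\eta_j|\leq C(D_0+e^{ct_i}). \]
If $\epsilon_0$ is small and $t_0$ is very negative, then $D_i$ stays small and $\chi_i$ stays in $\mathcal S$ for as long as $t_i\leq t_0$. So the iteration continues up to that time, and $|\chi_i-\chi|\leq C(D_0+e^{ct_i})$. This proves the estimate at the times $t_i$, and \eqref{eq:growth} covers the times in between.
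\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Take a noncollapsed ancient solution, and let $\F$, $\chi$ and $t_j$ be as in Theorem \ref{thm:backward}. Apply Theorem \ref{thm:stability} with $s=t_j$ and let $j\to\infty$. We get $D(t,\chi)\leq Ce^{ct}$, so the solution emerges from $(\F,\chi)$. The same argument gives this rate for any noncollapsed solution emerging from a pair.

For such a solution the basis $y(t)$ stays within a bounded distance of an orthonormal one. So $\F^\lambda R_m$ consists of the sections with $\|s\|_t^2=O(e^{\lambda t})$ as $t\to-\infty$. Thus the solution determines $\F$, and it determines $\chi$ as the limit of its potentials.

For existence, fix $(\F,\chi)$ and take the flows of Proposition \ref{prop:approx}. By Theorem \ref{thm:stability} they satisfy $D(t,\chi)\leq o(1)+Ce^{ct}$ on $[s,t_0]$ as $s\to-\infty$. On compact time intervals their potentials are therefore bounded on the fixed manifold $X$. Theorem \ref{thm:compact} makes the metrics uniformly equivalent to a fixed one, and parabolic regularity bounds all derivatives. A subsequence converges smoothly to a solution on $(-\infty,t_0)$, which extends to all times by \cite{Cao}. It has class $\K(A_0)$ and emerges from $(\F,\chi)$.

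For uniqueness, let $\varphi_t$ and $\varphi_t'$ be two noncollapsed solutions emerging from $(\F,\chi)$, and put $O(t)=\osc_X(\varphi_t'-\varphi_t)$. We know that $O(t)\leq Ce^{ct}$. We claim that there is a constant $C_2$, independent of $N$, such that
\[ O(t+N)\leq C_2\,O(t)\qquad\text{for all } t\leq t(N). \]
Take any sequence $t_j\to-\infty$ with $O(t_j)\neq0$, and work on $X_{t_j}$ as in the previous proof, with $\mathsf d_0\leq O(t_j)$. Both flows converge to the soliton flow. By \eqref{eq:growth} with $z=z'$, the functions $(v'-v)/O(t_j)$ subconverge to a solution $\psi$ of the linearised flow with $|\psi_s|\leq e^s$. By Lemma \ref{lem:linear}, $\|\psi_s-be^s\|_{L^2}\leq C$ for $s\geq1$. Subtract $O(t_j)be^s$ from $v'$ and apply \eqref{eq:nonconc} with $z=z'$. This bounds $\limsup O(t_j+N)/O(t_j)$ independently of $N$, and proves the claim.

Choose $N$ with $C_2e^{-cN}<1$. For $t\leq t(N)$ we then have
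\[ O(t)\leq C_2^{\,i}\,O(t-iN)\leq Ce^{ct}(C_2e^{-cN})^i \]
for every $i$, so $O(t)=0$. The two flows agree at very negative times, and hence at all times.
\end{proof}

\section{Applications to the K\"ahler-Ricci flow}

\begin{proof}[Proof of Corollaries \ref{cor:limit} and \ref{cor:lines}]
Suppose that a noncollapsed solution emerges from $(\F,\chi)$. Then every backward limit in Theorem \ref{thm:compact}(iii) is $(Z,\ddb\chi)$. The variety $Z$ is the central fibre of the special test-configuration obtained by restricting $\X$ to a general line through the origin. So Corollary \ref{cor:limit} follows from Theorem \ref{thm:precise}. Corollary \ref{cor:lines} follows by combining Theorem \ref{thm:precise} with Theorem \ref{thm:forward}.
\end{proof}

Corollary \ref{cor:examples} is a special case of the following.

\begin{theorem}\label{thm:cones}
Let $X$ be a Fano manifold, and let $D\subset X$ be a smooth divisor with $-K_X\sim_\Q rD$, where $1<r<n+1$. Suppose that $D$ admits a K\"ahler-Einstein metric. Then $X$ carries a noncollapsed ancient solution whose backward limit is a soliton on the projective cone over $(D,\mathcal O_D(D))$.
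\end{theorem}

\begin{proof}
For $\kappa>0$, filter $R_k$ by $\kappa(\mathrm{ord}_D-k)$. By Kodaira vanishing this defines an $\R$-degeneration $\F$ whose central fibre $Z$ is the projective cone. It is $\Q$-Fano because $r>1$.

We construct the soliton by the Calabi ansatz, as in \cite{Koi}. Let $\omega_D$ be the K\"ahler-Einstein metric in the class $2\pi c_1(\mathcal O_D(D))$, so that $\Ric\omega_D=(r-1)\omega_D$. Let $s$ be the logarithm of the squared norm on the normal bundle, for a Hermitian metric with curvature $\omega_D$. Consider circle-invariant metrics with moment map $x(s)\in(0,r)$ and horizontal part $(r-x)\omega_D$, and write $\psi(x)=dx/ds$. Here $x=0$ along $D$ and $x=r$ at the vertex. The Hamiltonian of $-\xi_\F$ is $-\kappa(x-1)$, and the soliton equation for this vector field is
\[ e^{\kappa x}(r-x)^{n-1}\psi(x)=\int_0^x(1-u)\,e^{\kappa u}(r-u)^{n-1}du. \]

The measure $(r-u)^{n-1}du$ on $[0,r]$ has barycentre $r/(n+1)<1$. The barycentre of $e^{\kappa u}(r-u)^{n-1}du$ increases to $r>1$ as $\kappa\to\infty$. So there is a unique $\kappa>0$ for which the integral vanishes at $x=r$. For this value, $\psi>0$ on $(0,r)$, with $\psi(0)=0$ and $\psi'(0)=1$, and $\psi\sim\frac{r-1}{n}(r-x)$ near $x=r$. Thus the metric is smooth along $D$ and has a continuous potential at the vertex. So $\F$ is repelling, and Theorem \ref{thm:main} applies.
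\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Apply Theorem \ref{thm:cones} with $r=(n+1)/d$. The forward limit is the Fubini-Study metric by Theorem \ref{thm:forward}. The solution determines $\F$, and hence $D$. So solutions related by an automorphism of $\pr^n$ and a translation in time come from projectively equivalent hypersurfaces, and an automorphism preserving the solution must preserve $D$. Every smooth cubic surface is K\"ahler-Einstein \cite{Tian}. These surfaces have four moduli, and the general one has no nontrivial automorphisms.
\end{proof}

\begin{remark}
Our classification does not cover collapsed solutions, such as the King-Rosenau solution on $\pr^1$. Nor does it cover ancient solutions whose K\"ahler class is not proportional to $c_1(X)$. In the noncollapsed case we expect the latter to correspond to repelling degenerations of the anticanonical model of a weak Fano manifold, together with a K\"ahler class, but we have not proved this.
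\end{remark}

\end{document}
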